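# Vortex Lattice and Giant Vortex in a Rotating Many-Body Bose Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider bosons in a rotating cylinder with hard walls, described by the three-dimensional many-body Schrödinger operator with a fixed weak repulsive potential. The size $L$ of the cylinder tends to infinity while the density near the wall stays fixed. We compute the vortex energy and the current of the ground state, from the first critical speed up to the giant vortex phase. The relative error tends to zero with the strength of the potential, uniformly in large $L$. This gives the first and third critical speeds and the Onsager–Feynman energy, with their exact constants, directly from quantum mechanics. It also gives the vortex distribution, in closed form, throughout the transition from the vortex lattice to the giant vortex.

## 1 Introduction

The mathematical theory of rapidly rotating Bose gases has been developed mostly for the Gross–Pitaevskii (GP) functional. For a flat trap, Correggi, Rindler-Daller and Yngvason [1] obtained the Thomas–Fermi (TF) energy. They asked for the next order, and for a description of the passage from the vortex lattice to the giant vortex predicted in [2]. The next order was computed in [3]. The speed at which the last vortices leave the bulk was identified in [4, 5, 6], and just below it they form one ring [6]. To our knowledge, the vortex distribution across the transition has not been determined even in GP theory.

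Less is known about the many-body problem. GP theory is exact when the particle number tends to infinity at fixed GP coupling and rotation [7], and the gas is then superfluid [8]. In that limit the container is comparable to the healing length. In the TF limit only the leading term has been derived [9], and it does not see the vortices. The derivation of the vortex term is posed as an open problem in [10]. Condensation at fixed density was recently proved for dilute hard spheres at rest [11]. We do not use that result: the states needed here lie a divergent amount of energy above the ground state at rest.

This paper treats both problems, for the many-body Hamiltonian with a weak potential at fixed density.

The setting is as follows. Let $v$ be radial and supported in the unit ball of $\mathbb R^3$, with $0\le v\le\lambda$ and $\hat v=\int v>0$. The container is $\mathcal C=\{r<L,\ |x_3|<L\}$ in cylindrical coordinates $(r,\vartheta,x_3)$. Fix $\bar\rho\in(0,1]$ and put
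$$\bar\mu=\hat v\bar\rho,\qquad \mu(x)=\bar\mu-\tfrac14\Omega^2(L^2-r^2).$$
On the bosonic Fock space over $L^2(\mathcal C)$, with Dirichlet conditions, let
$$\mathbb H_A=\sum_k\big[(-i\nabla_k-A(x_k))^2-\mu(x_k)\big]+\sum_{k<l}v(x_k-x_l),\qquad E(A)=\inf\operatorname{spec}\mathbb H_A .$$
For $A_\Omega=\frac\Omega2e_3\times x$ this is the Hamiltonian in the frame rotating with angular velocity $\Omega$, at chemical potential $\bar\mu-\Omega^2L^2/4$. We write $E=E(A_\Omega)$.

The energy $E^{\rm rig}=E(0)$ retains only the centrifugal force, and is the many-body counterpart of the TF energy. At fixed density its quantum corrections are expected to exceed the vortex energy, so the quantity to study is $E-E^{\rm rig}$. We set
$$\rho=\frac{\mu_+}{\hat v},\quad N^{\rm TF}=\int_{\mathcal C}\rho,\quad w=\min\Big\{L,\frac{2\bar\mu}{\Omega^2L}\Big\},\quad \Lambda=\tfrac12|\log\Omega|,\quad \mathcal E=N^{\rm TF}\Omega\Lambda .$$
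Here $w$ is the width of the gas, $|\nabla\mu|\le\bar\mu/w$, and $N^{\rm TF}$ is of order $\bar\rho L^2w$. The coupling and the angular velocity of [1] correspond to $\varepsilon^{-2}=\hat vN^{\rm TF}/4L$ and $\Omega L^2$.

Section 2 states the results regime by regime. Section 3 contains the proofs, and Section 4 lists what remains open.

## 2 Main Results

We write $X\simeq e$ if, for every $\delta>0$, there is $\lambda_0>0$ such that $\limsup_{L\to\infty}|X-e|\le\delta$ for all $v$ with $\lambda\le\lambda_0$ and all $\bar\rho\in(0,1]$. The number $\lambda_0$ depends only on $\delta$ and on the parameter $\omega$ below.

In each regime the answer is the value of
$$\mathcal V[\mathbf u]=\int_{\mathcal C}\rho\,\big\{|\mathbf u-A_\Omega|^2+\Lambda|\operatorname{curl}\mathbf u|\big\}$$
at an explicit velocity field $\mathbf u=\Gamma(r)e_\vartheta/r$. Here curl denotes the vertical component, and $\operatorname{curl}\mathbf u/2\pi$ is the vortex density. Functionals of this type are known in GP theory [12, 13, 14].

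### 2.1 The Regime $\Omega\sim L^{-2}\log L$

Let $\Omega_{c_1}=2L^{-2}\log L$. For $\omega\le1$ put $t=0$. For $\omega>1$ let $t\in(0,1)$ solve $1-t+t\log t=1/\omega$. Put $\Gamma=\frac\Omega2\min\{r^2,tL^2\}$.

**Theorem 2.1 (Onset of Vortices).** *If $\Omega=\omega\Omega_{c_1}$ with $\omega>0$ fixed, then*
$$\frac{E-E^{\rm rig}}{\mathcal E}\simeq\frac\omega4(1-t)^2+\frac t2 .$$

Below $\Omega_{c_1}$ this is the energy of a gas that stays at rest. Above it, vortices fill the region $r<\sqrt t\,L$.

### 2.2 The Regime $L^{-2}\log L\ll\Omega\ll(L^2\log L)^{-1/3}$

Here $\Gamma=\Omega r^2/2$, which is Feynman's uniform vortex density.

**Theorem 2.2 (Energy of the Vortex Lattice).** *In this regime*
$$\frac{E-E^{\rm rig}}{\frac12N^{\rm TF}\Omega|\log\Omega|}\simeq1 .$$

This is the many-body version of the main result of [3]. It includes the regime $\Omega\sim1/L$, called $\Omega\sim1/\varepsilon$ in [1], where the hole opens.

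### 2.3 The Regime $\Omega\sim(L^2\log L)^{-1/3}$

The gas now occupies a thin annulus, across which $y=\mu(x)/\bar\mu$ runs from $0$ to $1$. Let
$$\Omega_{c_3}=\big(2\bar\mu^2/(L^2\log L)\big)^{1/3}.$$
For $\omega\ge1$ put $y_1=y_2=\frac12$. For $\omega<1$ define $y_1<\frac12<y_2<1$ by
$$y_1=\frac{\omega^{3/2}}2,\qquad \frac{4y_2(1-y_2)^2(2+y_2)}{1+y_2^2}=\omega^3. \tag{2.1}$$
The left side of the second equation decreases from $1$ to $0$ on $[\frac12,1]$. Let $\gamma(y)=y+y_1^2/3y$ on $[y_1,y_2]$, extended continuously by constants. Put $\Gamma=\Omega r^2/2+\Omega Lw(\gamma(y)-y)$, so that $\operatorname{curl}\mathbf u=\Omega\gamma'(y)$.

**Theorem 2.3 (Transition to the Giant Vortex).** *If $\Omega=\omega\Omega_{c_3}$ with $\omega>0$ fixed, then*
$$\frac{E-E^{\rm rig}}{\mathcal E}\simeq\int_0^12y\Big\{\frac6{\omega^3}(\gamma-y)^2+\gamma'\Big\}dy .$$
*For $\omega\ge1$ the right side equals $1/3\omega^3$.*

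Thus the vortices occupy the band $y_1<y<y_2$, with density $\frac\Omega{2\pi}(1-y_1^2/3y^2)$. At the inner edge of the band the density jumps from zero to two thirds of Feynman's value. As $\omega\uparrow1$ the band shrinks to the middle circle of the annulus, and for $\omega\ge1$ the flow is irrotational. In the units of [4], $\Omega_{c_3}$ is the GP threshold $2/(3\pi\varepsilon^2|\log\varepsilon|)$.

### 2.4 The Current and the London Relation

Let $D=\nabla-iA$. A *field* is an $H^1$ function $\Xi$ on $\mathcal C$ with values in a Hilbert space. Its density and current are $n=\|\Xi\|^2$ and $j=\operatorname{Im}\langle\Xi,D\Xi\rangle$. The field of a Fock vector $\psi$ is $\Xi(x)=a_x\psi$. The bulk is
$$\mathcal B_\beta=\{x\in\mathcal C:\ \mu(x)\ge\beta\bar\mu,\ \operatorname{dist}(x,\partial\mathcal C)\ge\beta w\}.$$

**Theorem 2.4 (Current Asymptotics).** *In each of the three regimes, given $\delta>0$, the following holds for small $\lambda$ and large $L$. For every ground state, and every smooth horizontal vector field $\xi$ supported in $\mathcal B_\delta$ with $|\xi|+w|\nabla\xi|\le1$,*
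$$\Big|\int\xi\cdot\big(j-\rho(\mathbf u-A_\Omega)\big)\Big|\le\delta N^{\rm TF}\sqrt{\Omega\Lambda}.$$

In the two critical regimes $\sqrt{\Omega\Lambda}$ is the size of $\mathbf u-A_\Omega$. The statements above about vortex densities are meant in this averaged sense.

The proofs rest on an inequality valid for all states. Fix $\beta\in(0,1)$ and $K\ge1$, let $A$ be smooth, and assume that as $L\to\infty$
$$\Omega\to0,\qquad\Omega w^2\ge\beta\Lambda,\qquad|\nabla\times A|\le\Omega/\beta. \tag{2.2}$$
Put $R=1/(K\sqrt{\Omega\Lambda})$. Then $\Omega R^2\to0$ and $R/w\le1/(K\sqrt\beta\,\Lambda)$.

Let $\sigma$ be a smooth radial probability density supported in the unit ball, and $\sigma_s=s^{-3}\sigma(\cdot/s)$. Let $\alpha(z,x)$ be the integral of $A$ along the segment from $z$ to $x$. Define
$$\Xi_s(z)=\int\sigma_s(x-z)e^{-i\alpha(z,x)}\Xi(x)\,dx,$$
and let $j_s$ be the current of $\Xi_s$. Up to terms of norm $O(\Omega s)\int\sigma_s\|\Xi\|$,
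$$D\Xi_s=-\int\nabla\sigma_s\,e^{-i\alpha}\Xi=\int\sigma_se^{-i\alpha}D\Xi. \tag{2.3}$$
With av denoting an average, the *defect* $d(z,s)$ is defined by
$$\rho\,d=\big|\operatorname{av}_{B(z,s)}n-\rho\big|+|\sigma_s*n-\rho|+\big|\|\Xi_s\|^2-\rho\big|+s\,|\sigma_s*j-j_s|, \tag{2.4}$$
with all terms evaluated at $z$. A small defect means that the gas is condensed on scale $s$ and that the condensate carries the current.

Tile space by cubes of side $R$, and keep those within distance $3R$ of $\mathcal B_\beta$. Let $\mathcal Q$ consist of these cubes and all their dyadic subcubes $Q$ of side $s_Q\ge\Lambda^{10}$. Put
$$d_Q=\max\{d(z,s):\ z\in5Q,\ s_Q\le s\le2s_Q\}.$$

**Theorem 2.5 (London Relation on All Scales).** *Assume (2.2), let $\theta\in(0,1)$ and $\lambda\le\lambda_0(\beta,\theta)$. For large $L$ and every normalized $\psi$ of finite energy,*
$$\bar\rho\sum_{Q\in\mathcal Q}s_Q(d_Q-\theta)_+\le\frac{C}{\beta\,\theta^{2/3}}\Big(\langle\psi,\mathbb H_A\psi\rangle-E^{\rm rig}+o(\mathcal E)\Big).$$
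*The constant $C$ is absolute, and $o(\mathcal E)$ does not depend on $\psi$.*

The exact constants in Theorems 2.1–2.3 come from the fact that the exponent $2/3$ is less than one.

## 3 Proofs

Throughout, $o(1)$ refers to $L\to\infty$ with all other parameters fixed. The number $\eta>0$ is small and $\lambda\le\eta^{20}$. We write $\nabla^\perp=(-\partial_2,\partial_1,0)$.

### 3.1 The Three Regimes

**Proposition 3.1 (Lower Bound).** *Assume (2.2), let $\delta>0$ and $\lambda\le\lambda_0(\beta,\delta)$. Let $\zeta$ be supported in $\mathcal B_\beta$ and Lipschitz in $(x_1,x_2)$, with $0\le\zeta\le\frac12(1-\beta)\rho\Lambda$ and $|\nabla^\perp\zeta|\le\bar\rho\Lambda/\beta w$. Then for large $L$*
$$E(A)-E^{\rm rig}\ge\int\Big\{2\zeta\operatorname{curl}A-\frac{|\nabla^\perp\zeta|^2}\rho\Big\}-\delta\mathcal E. \tag{3.1}$$

The proof is in Section 3.2.

**Proof of Theorems 2.1–2.3.** In each regime, direct integration shows that $\mathcal V[\mathbf u]/\mathcal E$ converges to the asserted value. The vorticity lies in $[\Omega/2,\Omega]$ on a possibly empty range $r_1<r<r_2$, and vanishes elsewhere. The set $\{\mu>-\bar\mu\}$ has volume $O(N^{\rm TF}/\bar\rho)$, and on it $|\mathbf u-A_\Omega|^2\le C\Omega\Lambda$. Constants here may depend on $\omega$.

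*Upper Bound.* Let $\Phi_0\ge0$ be a ground state of $\mathbb H_0$ with a definite particle number. By Lemma 3.2 below, its density satisfies
$$n_0\le\rho+C\eta\bar\rho. \tag{3.2}$$
Let $|f|\le1$ and $g=\sqrt{1-|f|^2}$. For each set $S$ of particles, $\prod_{S}f\prod_{S^c}g\;\Phi_0$ is a bosonic trial function in the variables of $S$. This is Fock space localization, as in [15]. We sum over $S$, using $v\ge0$ and
$$|D(f\Phi_0)|^2+|\nabla(g\Phi_0)|^2=|\nabla\Phi_0|^2+\Phi_0^2(|Df|^2+|\nabla g|^2).$$
The result is
$$E-E^{\rm rig}\le\int n_0\big\{|Df|^2+|\nabla g|^2+\mu_+g^2\big\}. \tag{3.3}$$

Divide $[r_1,r_2]$ into intervals $[a_i,a_{i+1}]$ of length between $10\Omega^{-1/2}$ and $20\Omega^{-1/2}$, with midpoints $\bar a_i$. Put $\nu_i=\lfloor\Gamma(a_i)\rfloor$. Then $q_i=\nu_{i+1}-\nu_i$ is comparable to $\bar a_i\sqrt\Omega$. On the $i$-th ring let
$$f_0=(1-\chi_i(r))e^{i\nu_i\vartheta}+\chi_i(r)e^{i\nu_{i+1}\vartheta}.$$
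Here $\chi_i$ is nondecreasing and smooth on the scale $\Omega^{-1/2}$. It equals $0$ on the first quarter of the interval and $1$ on the last, with $\chi_i(\bar a_i)=\frac12$ and $\chi_i'(\bar a_i)=q_i/4\bar a_i$. Outside the rings put $f_0=e^{i\lfloor\Gamma\rfloor\vartheta}$.

The function $f_0$ has $q_i$ equally spaced zeros on $r=\bar a_i$, and its differential is conformal at each of them. If $\mathsf d$ is the distance to the zeros, it follows that
$$|D(f_0/|f_0|)|\le|\mathbf u-A_\Omega|+\mathsf d^{-1}\mathbf 1_{\{\Omega\mathsf d^2\le1\}}+C\sqrt\Omega .$$
Let $f$ have the phase of $f_0$ and the modulus $\sin\big(\frac\pi2\min\{1,\mathsf d,(1+\mu/\bar\mu)_+\}\big)$. Each zero contributes $2\pi\Lambda+O(1)$ per unit length to the integral of the bracket in (3.3). The cross terms and the cutoff in the hole contribute $o(\mathcal E)$. Hence
$$E-E^{\rm rig}\le\mathcal V[\mathbf u]+(C\eta+o(1))\mathcal E .$$

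*Lower Bound.* Suppose that $\zeta_0$ vanishes on the lateral boundary of the gas and satisfies
$$\nabla^\perp\zeta_0=\rho(\mathbf u-A_\Omega),\qquad 0\le\zeta_0\le\tfrac12\rho\Lambda,\qquad\zeta_0=\tfrac12\rho\Lambda\ \text{ on }\operatorname{supp}\operatorname{curl}\mathbf u. \tag{3.4}$$
Then $\int|\nabla^\perp\zeta_0|^2/\rho=\int\zeta_0(\Omega-\operatorname{curl}\mathbf u)$, so the integral in (3.1) equals $\mathcal V[\mathbf u]$. It suffices to have (3.4) up to factors $1+o(1)$.

For Theorem 2.1 take $\zeta_0=\bar\rho\int_r^L(\Omega r'/2-\Gamma/r')\,dr'$. Its maximum is $\frac14\bar\rho\Omega L^2(1-t+t\log t)$, attained on $r\le\sqrt t\,L$. This gives (3.4).

For Theorem 2.3 we have $\Lambda/\Omega w^2\to\omega^3/6$. Take $\zeta_0=\bar\rho\Omega w^2S(y)$ with $S(y)=\int_0^yy'(\gamma-y')dy'$. We need $S(1)=0$ and $0\le S\le\omega^3y/12$, with equality on the vortex band. For $\omega\ge1$ this holds because $S=y^2(1-y)/3$. For $\omega<1$ put $H=\omega^3y/12-S$. Then
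$$H=\tfrac13y(y-y_1)^2\ \text{ on }[0,y_1],\qquad H=0\ \text{ on }[y_1,y_2],$$
$$H'=(y-y_2)\big(y-y_1^2/3y_2\big)\ge0\ \text{ on }[y_2,1].$$
The second equation in (2.1) says that $S(1)=0$. Since $S'$ changes sign only once, $S\ge0$.

For Theorem 2.2 take $\zeta_0=\frac12\rho\Lambda\min\{1,(L-r)/\sqrt\beta\,w\}$. After the truncation below, the gradient term in (3.1) is $O(N^{\rm TF}\Lambda^2/w^2)=o(\mathcal E)$.

In all three cases
$$\zeta=(1-2\beta)\big(\zeta_0-\sqrt\beta\,\bar\rho\Lambda\big)_+\mathbf 1_{\{|x_3|\le L-\beta w\}}$$
is admissible for small $\beta$. As $L\to\infty$ and then $\beta\to0$, the integral in (3.1) divided by $\mathcal E$ tends to the asserted value. $\square$

**Proof of Theorem 2.4.** The upper bound and Theorem 2.5, used on the cubes of side $R$ with $K=1$, give $\int_{\mathcal B_\delta}n\le C_\delta N^{\rm TF}$. Let $A=A_\Omega+t\sqrt{\Omega\Lambda}\,\xi$ with $|t|\le1$. Taking the ground state as a trial state gives
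$$E(A)\le E-2t\sqrt{\Omega\Lambda}\int\xi\cdot j+C_\delta t^2\mathcal E .$$
We compare this with (3.1) for the function $\zeta$ above. For any $\delta'>0$, if $\beta$ and then $\lambda$ are small,
$$2t\sqrt{\Omega\Lambda}\int\xi\cdot(j-\nabla^\perp\zeta)\le(C_\delta t^2+\delta')\mathcal E .$$
Also $\|\nabla^\perp\zeta-\rho(\mathbf u-A_\Omega)\|_1\le\delta'N^{\rm TF}\sqrt{\Omega\Lambda}$. Take $t=\pm\sqrt{\delta'}$ with $\delta'$ small. $\square$

### 3.2 The Vortex Energy

We deduce Proposition 3.1 from Theorem 2.5. Let $M$ be a large power of $2$, and put $K=M^{10}$. Constants $C$ may depend on $\beta$ but not on $M$. We may assume $E(A)-E^{\rm rig}\le C\mathcal E$, since otherwise (3.1) is trivial.

*Step 1: A state with a definite phase.* Let $d_Q^*$ be the maximum of $d_{Q'}$ over cubes $Q'\in\mathcal Q$ of the same side within distance $\Lambda s_Q$. If $s_Q=R$, increase it by $1$. Call $Q$ *active* if $d_Q^*\ge1/20$. With $\varphi(x)=\langle\psi,a_x\psi\rangle$, define
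$$\mathcal G(\psi)=\langle\psi,\mathbb H_A\psi\rangle-\Lambda^{-4}\bar\rho\sum_Qs_Q\Big(d_Q^*+\frac{c_1}{\bar\rho}\operatorname{av}_{5Q}|\varphi|^2-\frac1{20}\Big)_+ .$$
The second term is a self-consistent version of Bogoliubov's symmetry-breaking field.

Since $|\varphi|^2\le n$, for a small absolute $c_1$ each bracket is at most $2(d_Q^*-1/80)_+$. By Theorem 2.5 the subtracted term is therefore $o(1)(\langle\psi,\mathbb H_A\psi\rangle-E^{\rm rig}+\mathcal E)$. Choose a normalized $\psi$ with $\mathcal G(\psi)\le\inf\mathcal G+1$. Then
$$\langle\psi,\mathbb H_A\psi\rangle\le E(A)+o(\mathcal E). \tag{3.5}$$

Call $(z,s)$ active if $z\in Q$ and $s_Q\le s\le2s_Q$ for some active $Q$. Let $\varphi_s=\langle\psi,\Xi_s\rangle$. We claim that at active points
$$\|\Xi_s(z)-\varphi_s(z)\psi\|^2\le C\Lambda^{-6}(1+d(z,s)). \tag{3.6}$$

To see this, let $f$ be $\sigma_s(\cdot-z)e^{i\alpha(z,\cdot)}$ normalized in $L^2$, and let $X=a(f)+a^*(f)$. We measure $X$ with unit accuracy. That is, we put $\psi_y=(2\pi)^{-1/4}e^{-(X-y)^2/4}\psi$ and give the normalized $\psi_y$ the probability $\|\psi_y\|^2dy$.

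By Plancherel's theorem, this mixture equals the mixture of the vectors $e^{itX}\psi$, with $t$ a centered Gaussian of variance $\frac14$. Conjugation by $e^{itX}$ replaces $a_x$ by $a_x+itf(x)$. So the mean of $\varphi$ is unchanged, and the one-particle density matrix increases by $\frac14|f\rangle\langle f|$. The latter changes $\bar\rho\sum s_{Q'}d^*_{Q'}$ by at most $C$.

The mean energy increases by at most $C(1+d(z,s))$. Indeed, odd powers of $t$ drop out, and $|f|^2\le Cs^{-3}\mathbf 1_{B(z,s)}$. The pairing term $\iint v\,\bar f\bar f\,\langle a_xa_{x'}\rangle$ is bounded by using $\|a^*(h)\psi\|\le\|a(h)\psi\|+\|h\|_2$ with $h=v(\cdot-x')f$.

After the measurement the mean variance of $X$ is at most $1$. Hence the mean of $\int_{5Q}|\varphi|^2$ increases by at least $\frac14(\operatorname{Var}_\psi X-1)$. All brackets in $\mathcal G$ are convex in the state, and the argument of the bracket belonging to $Q$ is nonnegative. Jensen's inequality and the choice of $\psi$ give
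$$\Lambda^{-4}s^{-2}(\operatorname{Var}_\psi X-1)\le C(1+d(z,s)).$$
The same holds with $if$ in place of $f$. Since $\|\sigma_s\|_2^2\le Cs^{-3}$ and $s\ge\Lambda^{10}$, (3.6) follows.

*Step 2: Vorticity.* We treat the smoothing scale as an extra coordinate, as in the degree estimate of [16]. Let $\Pi$ be a smooth, Lipschitz, rotation-equivariant map from $\mathbb C$ to the closed unit disc, with $\Pi(z)=z/|z|$ for $|z|\ge\frac12$. Put $u=\Pi(\varphi_s/\sqrt\rho)$ and $\tilde\jmath=\operatorname{Im}(\bar u\,Du)$, a one-form in $(z,s)$. Then $|Du|+|\partial_su|\le C(1+d)^{1/2}/s$.

At active points with $d\le\frac15$, (3.6) gives $|\varphi_s|^2=\rho(1+O(d)+o(1))$. It also gives $|u|=1$ and $j_s=|\varphi_s|^2\tilde\jmath+o(1)/s$. Consequently, at all active points,
$$|\sigma_s*j-\rho\tilde\jmath|\le C\bar\rho\,(d+o(1))/s. \tag{3.7}$$
For $d>\frac15$ this follows directly from (2.3) and (2.4).

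Define the two-form $\varpi=\mathbf 1_{\{d>1/10\}}(\mathrm d\tilde\jmath+\mathrm dA)$. The form $\mathrm d\tilde\jmath+\mathrm dA$ vanishes where $|\varphi_s|^2>\rho/4$. Hence $\varpi$ is smooth and closed, and it equals $\mathrm d\tilde\jmath+\mathrm dA$ at all active points.

Call $Q$ *bad* if $d_Q>1/10$. Let $b(s)$ be the sum of $s_Q(1+d_Q)$ over the bad cubes of side $s$. Then $\int|\varpi(z,s')|dz\le Cb(s)$ for $s\le s'\le2s$. Theorem 2.5 gives $\bar\rho\sum_sb(s)\le C\mathcal E$.

Put $s_0=R$. For $k\ge1$ put $t_k=2^{-i}M^{1-k}R$, $s_k=t_{k+1}/K$ and $b_k=b(s_k)$. We stop at the last index $k_*$ with $s_k\ge\Lambda^{10}$, and choose $0\le i<\log_2M$ so that
$$\bar\rho\sum_{k\ge1}b_k\le C\mathcal E/\log M. \tag{3.8}$$
Since $k_*\log M=(1+o(1))\Lambda$, the function $h=2\zeta/(k_*\log M)$ satisfies $h\le\rho$ and $|\nabla^\perp h|\le C\bar\rho/w$. Because $\varpi$ is closed,
$$\Big|\int h\,\varpi_{12}(\cdot,s_k)-\int h\,\varpi_{12}(\cdot,R)\Big|\le\frac{CR}w\,\mathcal E\le\frac{C\mathcal E}{K\Lambda}. \tag{3.9}$$

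*Step 3: Test functions.* This step is a dual form of the ball construction of Jerrard and Sandier [17, 18]. Fix $k\ge1$ and $x_3$. Let $P$ be the set of centers of the squares cut out of the bad cubes of side $s_k$.

For $t\in[t_{k+1},t_k]$ consider the components $O$ of the $t$-neighborhood of $P$. They correspond to the components of the forest formed by the edges shorter than $2t$ in a minimal spanning tree of $P$. Let $l_O$ be the total length of these edges in $O$. Then
$$|\partial O|\le2\pi t+\pi l_O,\qquad\int_0^\infty\sum_Ol_O\,\frac{dt}{t^2}\le2\,\#P .$$
For the first bound, add the discs one at a time. A disc attached along an edge of length $l$ shares a disc of radius $t-l/2$ with the previous union. By submodularity of the perimeter and the isoperimetric inequality, it adds at most $\pi l$.

Let $I_O=\int_Oh\,\varpi_{12}(\cdot,s_k)$. If $l_O\ge t$, we *select* $O$ when $I_O>0$. If $l_O<t$ and $O$ meets the support of $h$, then $O$ has diameter at most $3R$, consists of active points, and has $|u|=1$ on its boundary. Hence $\int_O\varpi_{12}\in2\pi\mathbb Z$, and we select $O$ when this number is positive. On such a component $h$ varies by $o(1)\bar\rho$. No other components are selected. In every case
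$$\mathbf 1_{\{O\text{ selected}\}}\Big(2I_O-\frac1t\int_{\partial O}h\Big)\ge I_O-C\bar\rho\frac{l_O}t-o(1)\bar\rho\int_O|\varpi| .$$

Define
$$\zeta_k(x)=\int_{t_{k+1}}^{t_k}\mathbf 1\{x\text{ lies in a selected component at radius }t\}\,\frac{dt}t .$$
This function is continuous in $(x_1,x_2)$. On the Voronoi cell of $p\in P$ it is radial, with slope $0$ or $-1/|x-p|$. Integrating the last inequality in $dt/t$ and $dx_3$, and using the coarea formula, we obtain
$$2\int h\zeta_k\varpi_{12}-\int h|\nabla^\perp\zeta_k|^2\ge\log M\int h\,\varpi_{12}-C\bar\rho b_k. \tag{3.10}$$

*Step 4: Conclusion.* Put $\xi_0=\rho^{-1}\nabla^\perp\zeta$, and $\xi_k=-\rho^{-1}h\nabla^\perp\zeta_k$ for $k\ge1$. Then
$$\|\xi_k\|_\infty\le\frac C{Ks_k}\quad(k\ge0),\qquad\bar\rho\|\xi_0\|_1\le CKR\,\mathcal E,\qquad\|\xi_k\|_1\le Cb_kt_k\quad(k\ge1). \tag{3.11}$$
Let $\xi=\sum_k\sigma_{s_k}*\xi_k$. The diamagnetic inequality $\mathbb H_{A+\xi}\ge E^{\rm rig}$ reads
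$$\langle\psi,\mathbb H_A\psi\rangle-E^{\rm rig}\ge2\int\xi\cdot j-\int|\xi|^2n .$$

For $l\ge1$ we have $d(\cdot,s_l)\le1/10$ on the support of $\xi_l$. So the cross terms in $\int|\xi|^2n$ total at most
$$C\bar\rho\sum_{k<l}\|\xi_k\|_\infty\|\xi_l\|_1\le C\bar\rho\sum_{l\ge1}b_l .$$
The diagonal terms are at most $\int\rho(1+d)|\xi_k|^2$. Each $\xi_k$ is supported on points active at scale $s_k$. By (3.7), the right side of the diamagnetic inequality is therefore at least
$$\sum_{k\ge0}\int\rho\big(2\xi_k\cdot\tilde\jmath(\cdot,s_k)-|\xi_k|^2\big)-C\bar\rho\sum_{k\ge1}b_k-C\bar\rho\sum_{k\ge0}\int\frac{|\xi_k|}{s_k}\big(d(\cdot,s_k)+o(1)\big).$$

In the last sum write $d\le(d-\theta)_++\theta$ with $\theta=M^{-12}$. Theorem 2.5 and (3.11) bound this term by
$$C\big(K^{-1}\theta^{-2/3}+\theta KM\big)\mathcal E\le C\mathcal E/M .$$

In the first sum we integrate by parts. The term $k=0$ equals
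$$\int\Big\{2\zeta\operatorname{curl}A-\frac{|\nabla^\perp\zeta|^2}\rho\Big\}-2\int\zeta\,\varpi_{12}(\cdot,R).$$
Since $h\le\rho$, a term with $k\ge1$ is at least the left side of (3.10) plus
$$2\int\zeta_k\big(\nabla^\perp h\cdot\tilde\jmath-h\operatorname{curl}A\big).$$
This correction is $o(1)\bar\rho b_k$, because $R/w\to0$ and $\Omega R^2\to0$. By (3.9), the sum over $k$ of $\log M\int h\varpi_{12}$ cancels $2\int\zeta\varpi_{12}(\cdot,R)$ up to $C\mathcal E/K$.

Together with (3.5) and (3.8), this proves (3.1) with $\delta=C/\log M$. $\square$

### 3.3 The London Relation

We relax the variational problem in two ways: Bose symmetry is dropped, and the kinetic energy of the phase gets a weight of at most $\frac12$. Inserting a particle into a relaxed minimizer then gains energy unless the modulus is nearly flat. In this section constants are absolute and $\eta\le\beta/2$.

A *state* is a function $\Psi=\Psi^0\oplus\Psi^1\in H_0^1(\mathcal C^N;\mathcal K^0\oplus\mathcal K^1)$, with arbitrary $N\ge0$ and arbitrary separable Hilbert spaces, such that
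$$|\Psi^0(X)|=|\Psi^1(X)|,\qquad|\langle\Psi^1(X),\Psi^1(X')\rangle|\le\langle\Psi^0(X),\Psi^0(X')\rangle \tag{3.12}$$
for all $X,X'$ in a set of full measure. This class is stable under direct sums and nonnegative multipliers. It is also stable under absorbing variables into the Hilbert spaces. Every wave function $\psi$ gives the state $(|\psi|\oplus\psi)/\sqrt2$, its *double*.

Let $D_k$ act as $\nabla_k$ on $\Psi^0$ and as $\nabla_k-iA(x_k)$ on $\Psi^1$. Put $W_k=|D_k\Psi|^2-|\nabla_k|\Psi||^2\ge0$. We consider functionals
$$\begin{aligned}\mathcal F[\Psi]=\int dX\Big\{&|\nabla|\Psi||^2+\Big(\text{const}+\sum_{k<l}v(x_k-x_l)+\sum_k(q-\mu)(x_k)\Big)|\Psi|^2\\&+\sum_k\Big(\tau(x_k)W_k+\xi(x_k)\cdot\operatorname{Im}\langle\Psi^1,D_k\Psi^1\rangle+\int P_k\,dx'\Big)\Big\},\end{aligned}\tag{3.13}$$
where
$$P_k=k^0(x_k,x')\langle\Psi^0(X),\Psi^0(X')\rangle+\operatorname{Re}\big[k^1(x_k,x')\langle\Psi^1(X),\Psi^1(X')\rangle\big]$$
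and $X'$ is $X$ with $x_k$ replaced by $x'$. We require that:

- $\frac14\le\tau\le\frac12$;
- the kernels are hermitian with $|k^1|\le k^0$, so that $P_k\ge0$ by (3.12);
- $|q|$, $|\xi|$ and $\int k^0(\cdot,x')dx'$ are at most $C\Lambda^{-10}$.

Let $F$ be the infimum of $\mathcal F$ over all normalized states.

**Proposition 3.2 (Flat Near-Minimizers).** *Let $x_*$ lie within $4R$ of $\mathcal B_\beta$, and let $B=B(x_*,10R)$. Let $m_0\ne0$ be a positive combination of indicators of balls in $B$ of radius at least $\Lambda^{10}$. For large $L$ there are a normalized $\Phi\ge0$ on some $\mathcal C^N$ and an $(N+1)$-particle state $\Psi'$, with symmetric modulus $\Theta$, such that*
$$\mathcal F[\Psi']\le(F+\bar\mu)\|\Psi'\|^2,\qquad\frac{N+1}{\|\Psi'\|^2}=(1+O(\eta))\rho(x_*),$$
$$\iint m_0(x)\frac{\big(\Theta(x,Y)^2-\Phi(Y)^2\big)^2}{\Theta(x,Y)^2}\,dx\,dY\le C\eta\int m_0. \tag{3.14}$$
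*Moreover, $\Theta(x,Y)$ is at least a positive multiple of $\Phi(Y)$ for $x\in B$.*

Quotients $0/0$ are read as $0$. The proof is in Section 3.3.1.

**Proof of Theorem 2.5.** We consider only cubes with $d_Q>\theta$. For each, choose $(z,s)$ attaining $d_Q$, and put $B_Q=B(z,s)$ and $\rho_Q=\rho(z)$.

Freeze the signs in (2.4), and the direction of the vector in its last term. This gives a quadratic form $l_Q$ and a number $c_Q$ such that $l_Q+c_Q\le\rho_Qd(z,s)$ for every field, with equality for the field of $\psi$. By (2.3), $l_Q$ consists of a potential $O(s^{-3})$, a current term $O(s^{-2})$ and a kernel $O(s^{-6})$, all supported in $B_Q$.

A state has the field $\Xi^0\oplus\Xi^1$ given by $x\mapsto\bigoplus_k\Psi|_{x_k=x}$. Put
$$\mathcal P_Q[\Psi]=-l_Q[\sqrt2\,\Xi^1]-c_Q\|\Psi\|^2-C_0\operatorname{av}_{B_Q}\big\|\Xi^0-\operatorname{av}_{B_Q}\Xi^0\big\|^2 .$$
For large $C_0$ its kernels satisfy $|k^1|\le k^0$. For a cube $T\in\mathcal Q$ of side $R$, with concentric ball $B_T$ of radius $10R$, put
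$$\mathcal L_T=\tau_0\sum_k\int\mathbf 1_{B_T}(x_k)W_k+\kappa\sum_{Q\subset T}s_Q\mathcal P_Q .$$
Here $\tau_0$ is an absolute constant with $\tau_0\sum_T\mathbf 1_{B_T}\le\frac14$, and $\kappa\le1$ is fixed below.

Let $\mathcal F_\emptyset$ be (3.13) with $\tau=\frac14$ and with const, $q,\xi,k^0,k^1$ equal to zero. For a set $\mathcal T$ of cubes $T$, let $\mathcal F_{\mathcal T}=\mathcal F_\emptyset+\sum_{T\in\mathcal T}\mathcal L_T$, which is again of the form (3.13). We claim that for $T\in\mathcal T$
$$F_{\mathcal T}\ge F_{\mathcal T\setminus\{T\}}-\kappa\theta\sum_{Q\subset T}s_Q\rho_Q-\bar\mu. \tag{3.15}$$

This is trivial if the sum is empty. Otherwise apply Proposition 3.2 to $\mathcal F_{\mathcal T}$, with $B=B_T$ and $m_0=\sum_{Q\subset T}s_Q^{-2}\mathbf 1_{B_Q}$. The normalized $\Psi'$ has the field $\sqrt{\rho'}\,\Theta(x,Y)U(x,Y)$, where $|U|=1$ and $\rho'=(1+O(\eta))\rho_Q$. Here integration over $Y$ includes an average over the slot occupied by $x$. The first term of $\mathcal L_T$ equals $\tau_0\rho'\mathsf E$, where
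$$\mathsf E=\int dY\int_{B_T}\Theta^2|DU|^2 .$$

Replacing $\Theta$ by $\Phi(Y)$ changes $\mathcal P_Q$ by at most $C\rho'\epsilon_Q$, where
$$\epsilon_Q=\int dY\operatorname{av}_{B_Q}|\Theta^2-\Phi^2|\,(1+s|DU|).$$

Now fix $a\in(0,1)$ and $Y$ with $\Phi(Y)>0$. Put $t=\operatorname{av}_{B_Q}(s|DU|-a)_+$. Let $V$ be either of the unit vector fields $\sqrt2U^0$ and $\sqrt2e^{-i\alpha}U^1$, and let $\bar V=\int\sigma_sV$. The Sobolev–Poincaré inequality from $W^{1,1}$ to $L^{3/2}$, together with $\Omega s^2\to0$, gives
$$\operatorname{av}|V-\bar V|^{3/2}\le C(t+a)^{3/2}.$$
Since $|V|=1$, it follows that
$$\operatorname{av}|V-\bar V|^2\le C(t+a^{3/2}),\qquad s\operatorname{av}\big(|V-\bar V||DU|\big)\le C(t+a^2).$$
The first quantity controls $1-|\bar V|^2$ and the last term of $\mathcal P_Q$. By (2.3), the second controls $s|\sigma_s*j-j_s|$. Hence
$$-\mathcal P_Q\le C\rho'\Big\{\eta+a^{3/2}+\epsilon_Q+\int dY\operatorname{av}_{B_Q}\Theta^2(s|DU|-a)_+\Big\}.$$

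The balls of each dyadic size have bounded overlap. Thus $\sum_Qs_Q^{-1}\mathbf 1_{B_Q}\le C\sqrt{m_0}$. Also, summing over dyadic $s$,
$$\sum_ss^{-2}(2s|DU|-a)_+\le C|DU|^2/a .$$
By (3.14) and the Schwarz inequality, $\sum s_Q\epsilon_Q\le C\sqrt\eta\,(\sum s_Q+\mathsf E)$. Therefore
$$-\sum_{Q\subset T}s_Q\mathcal P_Q\le C\rho'\Big\{(\sqrt\eta+a^{3/2})\sum_{Q\subset T}s_Q+\frac{\mathsf E}a\Big\}.$$
Choose $a=c\theta^{2/3}$, $\eta\le c\theta^2$ and $\kappa=ca$, with $c$ small. Then $\mathcal L_T\ge-\kappa\theta\sum s_Q\rho_Q$ on the normalized $\Psi'$, and (3.15) follows.

Remove the cubes $T$ one at a time using (3.15). Their number times $\bar\mu$ is $o(\mathcal E)$. We have $F_\emptyset\ge E^{\rm rig}$, because the absolute ground state without vector potential is bosonic. On the doubles of the $N$-particle components of $\psi$, the full functional sums to at most $\langle\psi,\mathbb H_A\psi\rangle-\kappa\sum s_Q\rho_Qd_Q$. Thus
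$$\kappa\sum s_Q\rho_Q(d_Q-\theta)\le\langle\psi,\mathbb H_A\psi\rangle-E^{\rm rig}+o(\mathcal E).$$
Since $\rho_Q\ge\beta\bar\rho/2$, the theorem follows. $\square$

#### 3.3.1 Technical Estimates

Fix $x_*\in\mathcal C$, and put
$$\mu_*=\max\{\mu(x_*),\eta\bar\mu\},\qquad\rho_*=\frac{\mu_*}{\hat v},\qquad\ell=\frac\eta{2\sqrt{\mu_*}},\qquad\bar n=\rho_*|B_\ell| .$$
Since $\lambda\le\eta^{20}$ and $\rho_*\le1$, we have $\ell\ge1$ and $\bar n\ge\eta^{-20}$. For real $\chi\in H^1_0(\mathcal C^N)$, extended by zero, write $\langle f\rangle=\int\sum_kf(x_k)\chi^2$.

**Lemma 3.1 (Local Energy).** *Let $p>0$ be integrable, let $\rho_*\le\varrho\le4\bar\rho$, and suppose $|\nabla\log p|,|\nabla\log\varrho|\le1/\ell$. Then*
$$\sum_k\int p(x_k)\Big\{|\nabla_k\chi|^2+\sum_{l\ne k}v(x_k-x_l)\chi^2\Big\}\ge\hat v\Big\{(2-C\eta)\langle p\varrho\rangle-(1+C\eta)\|\chi\|^2\!\int p\varrho^2\Big\}.$$

*Proof.* We use the cell method of [19], with cubes $T$ of side $b=\eta^{-1}\rho_*^{-1/3}$. Then $1/\eta\le b\le\eta\ell$.

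Split $\phi\in H^1(T\times T)$ into its mean $\bar\phi$ and a remainder $\phi'$, and use $\phi^2\ge(1-\eta)\bar\phi^2-\eta^{-1}\phi'^2$. The Sobolev inequality in one variable and the Poincaré inequality give $\iint v\phi'^2\le C\lambda\iint|\nabla\phi|^2$. Since $\iint_{T\times T}v\ge\hat v(b-2)^3$, we get
$$\iint v\phi^2\ge(1-C\eta)\hat vb^{-3}\iint\phi^2-C\eta^{-1}\lambda\iint|\nabla\phi|^2 .$$

Suppose $T$ contains $n$ particles, and let $\nu=b^3\min_T\varrho\in[\eta^{-3},4\eta^{-4}]$. Sum the last inequality over ordered pairs with the weight $t=\min\{1,2\nu/(n-1)\}$, or $t=1$ if $n\le1$. The gradient terms are absorbed by the kinetic energy, and
$$tn(n-1)\ge(2\nu-1)n-\nu^2 .$$
Multiply by $\min_Tp$ and sum over the cubes. $\square$

Taking $\varrho=4\bar\rho$ and $p=e^{-\operatorname{dist}(\cdot,\mathcal C)/\ell}$ shows that $\mathbb H_A$ and $\mathcal F$ are bounded below by $\bar\mu N$ minus a constant. So $F$ is finite and ground states exist.

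Let $G_\ell=(-\Delta+\ell^{-2})^{-1}$ on $\mathbb R^3$. Define $\ell'^{-2}=(2-C_1\eta)\mu_*$, with $C_1$ a large absolute constant.

**Lemma 3.2 (Local Density).** *Let $\Psi$ be a state, $\chi=|\Psi|$ and $\mathcal D=\mathcal F[\Psi]-F\|\Psi\|^2$. Let $0\le f\in L^1\cap L^\infty$ satisfy $\int fe^{2|x-x_*|/\eta w}\le(1+\eta)\int f$. Put $\mathcal D_f=C\eta^{-1}\|G_{\ell'}f\|_\infty\mathcal D$. Then for large $L$*
$$\langle f\rangle+\sum_k\int(G_\ell f)(x_k)|\nabla_k\chi|^2\le(1+C\eta)\rho_*\|\chi\|^2\!\int f+\mathcal D_f, \tag{3.16}$$
$$\langle f\rangle\le(1+C\eta)\langle\ell^{-2}G_\ell f\rangle+\mathcal D_f. \tag{3.17}$$

For the double of a positive ground state, with $A=0$ and $\mathcal F=\mathcal F_\emptyset$, we have $\mathcal D=0$. This gives (3.2).

*Proof.* Let $0\le p\le\eta$ and $c=1-p$. For each set $S$ of particles, regard $\prod_Sc\prod_{S^c}\sqrt{1-c^2}\;\Psi$ as a state in the variables of $S$. Apply $\mathcal F\ge F\|\cdot\|^2$ and sum over $S$. We use four facts:

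- Absorbing variables does not increase the kinetic energy of the modulus.
- The term $P_k\ge0$ is multiplied by $c(x_k)c(x')\le1$.
- The lost part of the terms containing $\tau$ and $\xi$ is at least $-o(1)(1-c^2)\chi^2$.
- $\int(|\nabla_k\chi|^2-|\nabla_k(c\chi)|^2)=\int((1-c^2)|\nabla_k\chi|^2+c\,\Delta c\,\chi^2)$.

Let $\varrho=\min\{\bar\rho,\rho_*e^{|x-x_*|/\eta w}\}$, so that $\mu\le\hat v\varrho$ in $\mathcal C$. We obtain
$$(2-3\eta)\sum_k\int p(x_k)\Big\{|\nabla_k\chi|^2+\sum_{l\ne k}v\,\chi^2\Big\}+\big\langle-(1-p)\Delta p-2(1+\eta)\hat v\varrho p\big\rangle\le\mathcal D. \tag{3.18}$$

Scale $f$ so that $\|G_{\ell'}f\|_\infty=\eta/3$. The choice $p=p_1=G_\ell f$ gives (3.17), because $\bar\mu\ell^2\le\eta/4$.

For (3.16) take $p=p_1+p_2$ with $p_2=(1+\eta)\ell^{-2}G_{\ell'}p_1$. The resolvent identity gives $p\le3G_{\ell'}f$, and
$$-\Delta p=f+\eta\ell^{-2}p_1-\ell'^{-2}p_2 .$$
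The kernel of $G_{\ell'}G_\ell$ is proportional to $\int_{1/\ell'}^{1/\ell}e^{-t|x|}dt$, so Lemma 3.1 applies to $p_2$. After inserting it in (3.18), the coefficients of $p_1$ and $p_2$ inside $\langle\cdot\rangle$ are nonnegative, by the choice of $\ell$ and $\ell'$. The remaining constant is at most
$$2(1+C\eta)\hat v\int p_2\varrho^2\le(1+C\eta)\rho_*\int f. \qquad\square$$

**Lemma 3.3 (Multipliers).** *There is a normalized state $\Psi$, with symmetric modulus $\Phi$, such that for every bounded $g\ge0$ with $g\Phi\in H_0^1$,*
$$\mathcal F[g\Psi]-F\|g\Psi\|^2\le\int\Phi^2\big(|\nabla g|^2+\eta\mu_*g^2\big).$$

Here $\Phi\nabla g$ means $\nabla(g\Phi)-g\nabla\Phi$.

*Proof.* If $\Psi=\bigoplus_j\Psi_j$ and $|\Psi_j|=u_j|\Psi|$, then $\sum u_j^2=1$ and $\tau\le\frac12$ imply
$$\mathcal F[\Psi]\le\sum_j\mathcal F[\Psi_j]-\frac12\int|\Psi|^2\sum_j|\nabla u_j|^2. \tag{3.19}$$

Start from a normalized state with $\mathcal F\le F+\eta\mu_*$. By (3.19) we may replace it by the normalized direct sum of its permuted copies. Now minimize $\mathcal F$ over the normalized states obtained from it by nonnegative symmetric multipliers. A minimizer exists, since a minimizing sequence is bounded in $H^1$ and its moduli are compact in $L^2$. Call it $\Psi$, and its value $F'$.

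The map $h\mapsto\mathcal F[h\Psi]-F'\|h\Psi\|^2$ is a permutation-invariant quadratic form $\mathfrak q$. Stationarity gives $\mathfrak q(h,1)=0$ for bounded symmetric $h$ with $h\Phi\in H_0^1$. By symmetrization it also holds for $h=g^2$. Thus
$$\mathfrak q(g,g)=\mathfrak q(g,g)-\mathfrak q(g^2,1)=\int\Phi^2|\nabla g|^2-\frac12\sum_k\iint P_k\,(g(X)-g(X'))^2 .$$
The last term is nonpositive, and $F'\le F+\eta\mu_*$. $\square$

**Proof of Proposition 3.2.** We insert a particle and hide its identity by means of an $\ell^4$ norm. The final comparison plays the role that the combination of an infrared bound with a sum rule plays in [20].

*Step 1: The trial state.* Let $t=\Lambda^{10}$, and put
$$J_t(x)=t^{-3}(1+|x|^2/t^2)^{-2},\qquad\phi=\big(1-|x-x_*|^2/(20R)^2\big)_+ .$$
Let $m=\phi^8m_1$, where $m_1$ is the multiple of $J_t*m_0$ for which $\int m=1/\rho_*$. Then
$$\frac{m_0}{\int m_0}\le C\frac m{\int m},\qquad\|m\|_\infty=o(1),\qquad J_\ell*m_1\le Cm_1,\qquad-\Delta m^{1/4}\le Ct^{-2}m^{1/4}.$$
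For the last bound use $|\nabla^im_1|\le Ct^{-i}m_1$ for $i=1,2$. The negative term $-2|\nabla\phi|^2$ in $-\Delta\phi^2$ absorbs the terms linear in $\phi$.

Take $\Psi$ and $\Phi$ from Lemma 3.3. For $X=(x_0,\dots,x_N)$ let $X_j$ be $X$ without $x_j$. Define
$$\psi_j=m(x_j)^{1/4}\Phi(X_j),\quad\Theta=\Big(\sum_j\psi_j^4\Big)^{1/4},\quad g_j=\frac{\psi_j}\Theta,\quad u_j=g_j^2,\quad\chi_j=g_j\psi_j=u_j\Theta .$$
Each $\chi_j$ is a Lipschitz function of $(\psi_0,\dots,\psi_N)$, and $\sum\chi_j^2=\Theta^2$.

Let $\Psi_j'$ be $g_jm(x_j)^{1/4}\Psi(X_j)$, with its second component multiplied by $e^{i\alpha(x_*,x_j)}$. The state $\Psi'=\bigoplus_j\Psi_j'$ has modulus $\Theta$. Put
$$Z=\int\chi_0^2=\frac{\|\Psi'\|^2}{N+1},\qquad\mathcal D_0=\int\psi_0^2|\nabla g_0|^2,\qquad V=\int\chi_0^2\sum_{k\ge1}v(x_0-x_k).$$

We bound $\mathcal F[\Psi'_0]$ by applying Lemma 3.3 for fixed $x_0$, and the bound on $-\Delta m^{1/4}$ in the variable $x_0$. This gives
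$$\mathcal F[\Psi_0']\le FZ+\mathcal D_0+V-(1-C\eta)\mu_*Z .$$
Since $\Theta^2|\nabla u_j|^2=4\psi_j^2|\nabla g_j|^2$, (3.19) yields
$$0\le\frac{\mathcal F[\Psi']}{N+1}-FZ\le V-\mathcal D_0-(1-C\eta)\mu_*Z. \tag{3.20}$$

From now on Lemma 3.2 is applied to $g_0m(x_0)^{1/4}\Psi$ for fixed $x_0$, and then integrated over $x_0$. By Lemma 3.3, the integral of $\mathcal D$ is at most $\mathcal D_0+\eta\mu_*Z$.

Take $f=v(\cdot-x_0)$. Then $\|G_{\ell'}f\|_\infty\le\lambda$, and $G_\ell f\ge c\hat v/\ell$ on $B(x_0,2\ell)$. With
$$T_0=\sum_{k\ge1}\int_{|x_k-x_0|\le2\ell}|\nabla_k\chi_0|^2,$$
inequality (3.16) gives
$$V+c\hat vT_0/\ell\le(1+C\eta)\mu_*Z+\mathcal D_0/2 .$$
Together with (3.20), this proves the energy bound of the proposition, and also
$$\mathcal D_0+\int|\nabla_0\chi_0|^2\le C\eta\mu_*Z,\qquad\ell^2T_0\le C\eta\bar nZ,\qquad V\ge(1-C\eta)\mu_*Z. \tag{3.21}$$

*Step 2: The new particle has about $\bar n$ neighbors.* Let $B_z=B(z,\ell)$, and let $n_z$ be the number of particles in $B_z$. We claim that
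$$\int dz\int\mathbf 1_{B_z}(x_0)\min\{n_z,\bar n\}\,\chi_0^2\ge(1-C\eta)\bar n|B_\ell|Z. \tag{3.22}$$

Consider the two probability densities
$$f_1=\hat v^{-1}\ell^{-2}G_\ell v(\cdot-x_0),\qquad f_2=|B_\ell|^{-2}(\mathbf 1_{B_\ell}*\mathbf 1_{B_\ell})(\cdot-x_0).$$
We have $f_1\ge2c_0f_2$ for an absolute $c_0>0$, and $\|G_{\ell'}f_1\|_\infty\le C/\ell$. By (3.17) and (3.21), $\langle f_1\rangle\ge(1-C\eta)\rho_*Z$. By (3.16),
$$\langle f_1-c_0f_2\rangle\le(1+C\eta)(1-c_0)\rho_*Z .$$
Hence $\langle f_2\rangle\ge(1-C\eta)\rho_*Z$. This gives (3.22) with $n_z$ in place of the minimum.

To truncate, fix $\varsigma$ with $\mathbf 1_{B_\ell}\le\varsigma\le\mathbf 1_{B_{(1+\eta)\ell}}$ and $|\nabla\varsigma|\le C/\eta\ell$. Put
$$\tilde n=\sum_{k\ge1}\varsigma(x_k-z)^2\ge n_z-1,\qquad h=\min\{1,(\tilde n-\bar n)_+/\eta\bar n\}.$$
Then $|\nabla h|^2\le C/(\eta^4\ell^2\bar n)\le\ell^{-2}$. Apply (3.16) with the multiplier $hg_0$ and $f=\varsigma(\cdot-z)^2$, for which $\|G_{\ell'}f\|_\infty\le C\ell^2$. Since $(\tilde n-\bar n)_+\le\eta\bar n+h^2(\tilde n-\bar n)$, we find
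$$\int dz\int\mathbf 1_{B_z}(x_0)(n_z-\bar n)_+\chi_0^2\le C(\eta\bar n+\eta^{-1})|B_\ell|Z .$$
This proves (3.22).

*Step 3: Exchange with the neighbors.* Define
$$H_z(X)=\Big(\sum_j\varsigma(x_j-z)^2u_j^2\Big)^{1/2},\qquad I=\int dz\int\mathbf 1_{B_z}(x_0)\,\psi_0^2H_z .$$
The function $H_z$ is symmetric in $X$, and $\psi_0^2=\chi_0\Theta$. With all sums over the particles in $B_z$,
$$I\ge\frac1{N+1}\int dz\int\Big(\sum\chi_j\Big)\Big(\sum\chi_j^2\Big)^{1/2}.$$
By the Schwarz inequality the integrand is at least $n_z^{-1/2}(\sum\chi_j)^2$. It is therefore at least
$$\frac{\min\{n_z,\bar n\}}{\sqrt{\bar n}}\Big\{\sum\chi_j^2-\frac1{2n_z}\sum_{j,k}(\chi_j-\chi_k)^2\Big\}.$$
The function $\chi_k$ is $\chi_0$ with $x_0$ and $x_k$ exchanged. The Poincaré inequality on $B_z\times B_z$, where $n_z$ is constant, gives
$$\iint(\chi_0-\chi_k)^2\le C\ell^2\iint\big(|\nabla_0\chi_0|^2+|\nabla_k\chi_0|^2\big).$$
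Now (3.21) and (3.22) imply
$$I\ge(1-C\eta)\sqrt{\bar n}\,|B_\ell|Z. \tag{3.23}$$

*Step 4: Moving the new particle away.* Let $\Phi(Y)>0$ and $\phi(x')>0$. Integration along the segments from $x'$ to the points of $B$ gives
$$H_z(x',Y)\le\operatorname{av}_BH_z(\cdot,Y)+C\int_{\operatorname{conv}(x',B)}\frac{|\nabla_0H_z(x,Y)|}{|x-x'|^2}\,dx .$$
Insert this in $I$, where $\psi_0^2=\sqrt{m(x')}\,\Phi(Y)^2$. Since $\int H_z^2dz\le\|\varsigma\|_2^2$ for every configuration, the first term contributes at most $(1+C\eta)|B_\ell|^{3/2}\rho_*^{-1/2}$.

On the convex hull we have $\phi(x')\le C\phi(x)$. So the second term contributes at most
$$\int dz\int\Phi(X_0)^2\,\xi_z(x_0)\,|\nabla_0H_z|,\qquad\xi_z(x)=\frac{C\ell\,\phi(x)^4\sqrt{m_1(z)}}{(1+|x-z|/\ell)^2}.$$
In three dimensions this kernel is square integrable:
$$\int\xi_z(x)^2dz\le C\ell^5\phi^8J_\ell*m_1\le C\ell^5m(x).$$
Next, the symmetry of $H_z$ and $\Theta$, the triangle inequality and (3.21) give
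$$\int dz\int\Theta^2|\nabla_0H_z|^2=\int dz\int\frac{\Theta^2|\nabla H_z|^2}{N+1}\le\int dz\int\Theta^2\big|\nabla\big(\varsigma(x_0-z)u_0\big)\big|^2\le\frac{C\ell Z}\eta .$$
Write $\Phi(X_0)^2=\chi_0\Theta/\sqrt{m(x_0)}$ and apply the Schwarz inequality. The second contribution is then at most $C\eta^{-1/2}\ell^3Z$, which is less than $\eta\sqrt{\bar n}\,|B_\ell|Z$. Comparison with (3.23) gives
$$Z\le(1+C\eta)/\rho_* .$$

*Step 5: Flatness.* By symmetry, and by (3.16) with $f=m$,
$$\int m(x_0)\Theta^2=\int\chi_0^2\sum_{j=0}^Nm(x_j)\le(1+C\eta)Z .$$
Also $Z=\int m(x_0)\Phi(X_0)^4/\Theta^2$. Therefore
$$0\le\int m(x_0)\Big(\frac{\Phi(X_0)^2}\Theta-\Theta\Big)^2\le(2+C\eta)Z-\frac2{\rho_*}\le C\eta\int m .$$
This proves (3.14), and shows that $Z=(1+O(\eta))/\rho_*$. Finally, $\Theta\ge m(x_0)^{1/4}\Phi(X_0)$. $\square$

## 4 Conclusions and Perspectives

For a weak repulsive potential, the many-body ground state in a flat trap has the vortex energy and the current predicted by GP theory, however large the container is compared with the healing length. The vortex lattice turns into a giant vortex through the continuous narrowing of the band described in Section 2.3.

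The results have three limits.

- The potential must be weak, so hard cores are not covered.
- At a fixed potential the relative error is small, but we do not show that it vanishes. That would require proving that the superfluid fraction is exactly one despite the depletion of the condensate, a question raised in [8].
- We determine the averaged vorticity. The estimates do not exclude a small number of vortices above $\Omega_{c_3}$, and they do not show that the lattice is triangular.
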